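\documentclass[11pt,reqno]{amsart}
\usepackage{amsthm,amsmath,amsfonts,amssymb,hyperref}

\def\ub{\underline{u}}
\def\Lb{\underline{L}}
\def\R{\mathbb{R}}
\def\Sp{\mathbb{S}^2}
\def\p{\partial}
\def\eps{\varepsilon}
\def\cN{\mathcal{N}}
\def\cD{\mathcal{D}}
\def\cR{\mathcal{R}}
\def\cK{\mathcal{K}}
\def\cX{\mathcal{X}}

\newtheorem*{MTone}{Main Theorem 1}
\newtheorem*{MTtwo}{Main Theorem 2}
\newtheorem*{MTthree}{Main Theorem 3}
\newtheorem*{MAE}{Main A priori Estimates}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title[Sharp amplitude of short pulses]{The Sharp Amplitude of Short Pulses for Wave Systems with Null Forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
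We determine, up to a constant factor, how large a pulse of width $\delta$ can be if it is to propagate between radius one and null infinity for every null form wave system on $\R^{3+1}$. The amplitude known to be admissible, by work of Wang--Yu and Miao--Pei--Yu, is $\delta^{1/2}$. The true threshold depends on the angular regularity of the profile. It is $\delta^{1/2}|\log\delta|$ for smooth profiles and $\delta^{(\sigma-2)/(2\sigma-2)}$ for profiles of Gevrey class $\sigma\geq2$. For $\sigma=2$ the amplitude is independent of $\delta$ and the energy is of order $\delta^{-1}$.

We prove existence below the threshold and breakdown above it, both for radiation fields and for compactly supported Cauchy data.
\end{abstract}
\maketitle

\section{Introduction}

The subject of this paper is the system
\begin{equation}\label{main}
\Box\varphi=Q(\nabla\varphi,\nabla\varphi),\qquad \varphi:\R^{3+1}\to\R^n,\qquad \Box=-\p_t^2+\triangle .
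\end{equation}
Each component of the right hand side is a linear combination, with constant coefficients, of the null forms
\begin{align*}
Q_0(\nabla\varphi^J,\nabla\varphi^K)&=-\p_t\varphi^J\p_t\varphi^K+\nabla_x\varphi^J\cdot\nabla_x\varphi^K,\\
Q_{\alpha\beta}(\nabla\varphi^J,\nabla\varphi^K)&=\p_\alpha\varphi^J\p_\beta\varphi^K-\p_\beta\varphi^J\p_\alpha\varphi^K .
\end{align*}
We consider waves of amplitude $A$ concentrated in a spherical shell of thickness $\delta$. Their energy is of order $A^2/\delta$, and we ask how large $A$ may be.

\subsection{Earlier Results}
In three space dimensions, general quadratic terms can make small solutions blow up (John \cite{J}). Under the null condition small solutions are global (Christodoulou \cite{Ch86}, Klainerman \cite{K86}). Nirenberg's example $\Box\varphi=-Q_0(\nabla\varphi,\nabla\varphi)$, which is linear in $e^\varphi$, shows that large ones need not be; see \cite{K80}.

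Short pulses were introduced by Christodoulou \cite{Ch09} for the Einstein equations, and the method was developed by Klainerman and Rodnianski \cite{KR}. Wang and Yu \cite{WY} brought it to \eqref{main}. They prescribed a radiation field of width $\delta$ and amplitude $\delta^{1/2}$, with a fixed smooth profile, on past null infinity, and solved up to $t=-1$ for small $\delta$. Reversing time, they obtained future global solutions of large energy. Miao, Pei and Yu \cite{MPY} treated compactly supported Cauchy data of the same amplitude, subject to an outgoing constraint on $(\p_t+\p_r)^k\varphi$ up to a high order. In both papers the energy stays bounded as $\delta\to0$ with the profile fixed. Yang \cite{Y} found another class of data of large energy, located far from the origin. In two space dimensions, Ding, Dong and Xu \cite{DDX} proved global existence for amplitudes $\delta^{\alpha}$, $\frac12<\alpha<1$, under a first order constraint only. For the general scattering problem from infinity see \cite{LS,KK}. For a recent almost scale invariant small data theorem based on angular regularity see \cite{ZZ}.

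Critical exponents for short pulses are known for certain quasilinear equations \cite{DLY,DXY1,DXY2}. There the threshold is set by a term that violates the null condition at some order. The system \eqref{main} has no such term. To our knowledge, the amplitude $\delta^{1/2}$ for general systems \eqref{main} has been neither improved nor shown to be optimal.

The mechanism behind our threshold was found, for plane waves, by Anderson and Zbarsky \cite{AZ}. They showed that a plane wave which excites only $Q_0$ is stable. If it excites the forms $Q_{\alpha\beta}$, linear perturbations can grow like $e^{c\sqrt t}$, and for a special system they derived blow-up. Our counterexample is a spherical counterpart of this instability.

\subsection{Main Results}
Let $r=|x|$, $\omega=x/r$, and
\[
u=\tfrac12(t-r),\qquad \ub=\tfrac12(t+r),\qquad L=\p_t+\p_r,\qquad \Lb=\p_t-\p_r .
\]
Throughout, $0<\delta\leq\frac18$.

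A \emph{weight} is a continuous nondecreasing function $m:[1,\infty)\to[1,\infty)$ such that $m(k)/\sqrt k$ is nonincreasing. Then $k/m(k)$ increases strictly to infinity, so there is a unique $k_\delta\geq1$ with $k_\delta/m(k_\delta)=\delta^{-1/2}$. The \emph{critical amplitude} is
\begin{equation}\label{Am}
A_m(\delta)=\delta^{1/2}m(k_\delta)=\delta k_\delta=\frac{m(k_\delta)^2}{k_\delta}.
\end{equation}
Note that $\delta^{1/2}\leq A_m(\delta)\leq m(1)^2$. Let $\Pi_\ell$ be the projection on the spherical harmonics of degree $\ell$, and let $\Lambda=\sum_\ell(\ell+1)\Pi_\ell$. For functions on $\Sp$ we set
\[
\|f\|_{N,\rho}=\|\Lambda^Ne^{\rho m(\Lambda)}f\|_{L^2(\Sp)} .
\]
Thus $\|\cdot\|_{N,0}$ is the $H^N$ norm. A \emph{profile} is a function $\psi\in C_c^\infty((0,1)\times\Sp;\R^n)$. We write
\[
[\psi]_{N,\rho}=\sup_s\|\p_s\psi(s,\cdot)\|_{N,\rho},
\]
and $\mathcal G_m$ is the set of profiles with $[\psi]_{N,2}<\infty$ for all $N$.

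We begin with the Cauchy problem. Let $(\varphi,\p_t\varphi)|_{t=1}=(\varphi^{(0)},\varphi^{(1)})$ be smooth and compactly supported in $\{r<1+2\delta\}$. For $0\leq s\leq1$ put
\[
f_k(s,\omega)=L^k(r\varphi)\big|_{t=1,\ r=1+2\delta(1-s)},
\]
where higher time derivatives are computed from \eqref{main}. The size of the pulse and the size of the remainder are
\begin{align*}
\mathcal P&=\sup_s\big(\|\p_sf_0\|_{24,1}+\|f_1\|_{24,1}\big),\\
\mathcal S&=\sup_s\sum_{k=2}^4\|f_k\|_{H^{20}}+\|(\varphi^{(0)},\varphi^{(1)})\|_{C^{24}(\{r\leq1\})}.
\end{align*}

\begin{MTone}
Let $m$ be a weight.

\textup{(a)} There is $\eps=\eps(Q,m)>0$ with the following property. If $\mathcal P\leq\eps A_m(\delta)$ and $\mathcal S\leq\eps$, then \eqref{main} has a smooth solution on $[1,\infty)\times\R^3$ with these data, and $|\varphi|\leq C\eps/t$.

\textup{(b)} For each $\psi\in\mathcal G_m$ there are $c,C>0$ such that, for all $\delta$ and all $0<A\leq c$, there exist data with
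\begin{equation}\label{realize}
\mathcal P+\mathcal S\leq CA,\qquad \|f_0-A\psi\|_{C^1([0,1]\times\Sp)}\leq C\delta A .
\end{equation}
\end{MTone}

Take $A$ to be a small multiple of $A_m(\delta)$. Then, for small $\delta$, every nonzero $\psi\in\mathcal G_m$ gives a global solution with data supported in $\{r<2\}$ and energy at least $c\,A_m(\delta)^2/\delta$.

The second theorem is set in the situation of \cite[Main Theorem 2]{WY}.

\begin{MTtwo}
Let $m$ be a weight. There is $\eps=\eps(Q,m)>0$ with the following property. If $\psi$ is a profile, $A>0$ and
\[
A\,[\psi]_{7,1}\leq\eps A_m(\delta),
\]
then \eqref{main} has a smooth solution on $\{\ub\leq0\}\cup\{\ub\leq\delta,\ u\leq-1\}$ such that
\begin{equation}\label{rad}
\varphi=0\ \text{ for }\ub\leq0,\qquad
\lim_{u\to-\infty}r\varphi=A\,\psi\Big(\frac{\ub}{\delta},\omega\Big)\ \text{ uniformly for }0\leq\ub\leq\delta .
\end{equation}
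The function $r\varphi$ is smooth in $(1/u,\ub,\omega)$ up to $1/u=0$. The solution is unique among those for which $r\varphi$ is $C^2$ in these variables.
\end{MTtwo}

This domain contains the region $\{\ub\leq\delta,\ t\leq-1\}$ of \cite{WY}. The third theorem shows that $A_m(\delta)$ cannot be enlarged by more than a constant factor. It concerns the system
\begin{equation}\label{example}
\Box\varphi^1=0,\qquad
\Box\varphi^2=-Q_0(\nabla\varphi^2,\nabla\varphi^2)+Q_{12}(\nabla\varphi^1,\nabla\varphi^2).
\end{equation}

\begin{MTthree}
Let $m$ be a weight with $m(k)/\log k\to\infty$. There are a profile $\psi\in\mathcal G_m$ and constants $\delta_0,c,C>0$ such that the following holds whenever $\delta\leq\delta_0$ and $A\geq1200\,A_m(\delta)$.

\textup{(a)} The system \eqref{example} has no $C^2$ solution on $\{\ub\leq\delta,\ u\leq-2\}$ satisfying \eqref{rad}.

\textup{(b)} If also $A\leq c$, there are Cauchy data with $\mathcal P+\mathcal S\leq CA$ for which \eqref{example} has no smooth solution on $[1,2]\times\R^3$.
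\end{MTthree}

The range of $A$ in (b) is nonempty for small $\delta$ when $m(k)=o(\sqrt k)$. We spell out two special cases. The first assumes no more about the profile than \cite{WY} does.

\begin{corollary}\label{smooth}
For every profile $\psi$ and every $K>0$, Main Theorems 1 and 2 give solutions of amplitude $A=K\delta^{1/2}|\log\delta|$ for all small $\delta$. Conversely, suppose $A(\delta)/(\delta^{1/2}|\log\delta|)\to\infty$ as $\delta\to0$. Then there is a weight for which Main Theorem 3 applies with $A=A(\delta)$ for all small $\delta$.
\end{corollary}

A profile is of \emph{angular Gevrey class $\sigma$} if $\sup_s\|\Pi_\ell\p_s\psi\|_{L^2}\leq Ce^{-c\ell^{1/\sigma}}$ for some $c,C>0$.

\begin{corollary}\label{gevrey}
Let $2\leq\sigma<\infty$ and $\alpha=\frac{\sigma-2}{2\sigma-2}$. For every profile of angular Gevrey class $\sigma$ there is $c>0$ such that Main Theorems 1 and 2 give solutions of every amplitude $A\leq c\,\delta^\alpha$. For some profile of this class, Main Theorem 3 applies whenever $A\geq1200\,\delta^\alpha$ and $\delta$ is small.
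\end{corollary}

\begin{remark}\label{Q0}
If only $Q_0$ occurs in \eqref{main}, then Main Theorems 1(a) and 2 hold with $m\equiv1$ and with $A_m(\delta)$ replaced by $1$. This includes all scalar equations, for which Nirenberg's transformation is also available. So the threshold is sharp for the class of all systems \eqref{main}, not for each individual system, and a counterexample needs at least two unknowns.
\end{remark}

Main Theorem 1 retains an outgoing constraint of order four, through $\mathcal S$. We do not prove that it can be reduced to first order.

\subsection{Comments on the Proof}
The following heuristic explains \eqref{Am}; it is not used in the proofs. We map the region occupied by the pulse to a unit square with null coordinates $(y,s)$. A perturbation of angular frequency $k$ then roughly obeys
\[
\p_y\p_s\phi=(-\delta k^2+iAk)\phi .
\]
It is amplified by $e^{c\sqrt{Ak}}$ until $k$ reaches $A/\delta$, where the first term saturates the growth. Data of size $e^{-m(k)}$ survive if $Ak\lesssim m(k)^2$ for $k\leq A/\delta$. This is the condition $A\lesssim A_m(\delta)$.

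For existence we use the multiplier $e^{\rho m(\Lambda)}$ with a radius $\rho$ that decreases in both null directions. Multipliers with a varying radius are classical; see for instance \cite{FT}. Here they give two bounds for an angular derivative. A Hardy inequality across the pulse is efficient for $k\leq k_\delta$, and the angular part of the energy is efficient for $k\geq k_\delta$. Together they lose exactly the factor $A_m(\delta)^{-1}$.

The Cauchy problem is divided, as in \cite{WY,MPY}, into a pulse region and a small data region. In the latter we use Christodoulou's conformal method \cite{Ch86} and Rendall's reduction of characteristic problems to Cauchy problems \cite{R}.

For breakdown, the function $e^{\varphi^2}$ solves a linear equation and must be positive. Positivity bounds its harmonics by a power of the frequency. A duality argument shows that the harmonic of frequency about $k_\delta$ violates this bound.

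\section{Preliminaries}

We write $\Omega$ for any of the fields $\Omega_{ij}=x_i\p_j-x_j\p_i$, and $\Delta_\omega$ for the Laplacian of the unit sphere. Unless stated otherwise, implicit constants may depend on $Q$, $m$ and the number of derivatives, but not on $\delta$ or $A$.

\subsection{Null Forms in the Pulse Region}
We use two systems of coordinates $(y,s)\in[0,1]^2$:
\begin{align}
&\text{incoming:}& y&=-1/u,& s&=\ub/\delta,& h&=1+\delta ys;\label{in}\\
&\text{outgoing:}& y&=1-1/\ub,& s&=1+u/\delta,& h&=1+\delta(1-y)(1-s).\label{out}
\end{align}
In both, $y$ and $s$ increase towards the future. Past null infinity is $y=0$ in \eqref{in}, and future null infinity is $y=1$ in \eqref{out}. The function $a=h^{-2}$ satisfies
\begin{equation}\label{a}
\tfrac12\leq a\leq1,\qquad |\p_ya|+|\p_sa|\leq\tfrac12a .
\end{equation}

\begin{lemma}\label{reduction}
Let $P=\p_y\p_s-\delta a\Delta_\omega$. In either system,
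\begin{equation}\label{box}
P(r\varphi)=-\delta ar^3\,\Box\varphi .
\end{equation}
For $\Phi=r\varphi$, equation \eqref{main} becomes
\begin{equation}\label{reduced}
P\Phi=\cN(\Phi,\Phi).
\end{equation}
Each component of $\cN(\Phi,\Psi)$ is a finite sum of terms
\begin{equation}\label{terms}
c(y,s)\,p(\omega)\,(X\Phi^J)(Y\Psi^K),
\end{equation}
with $X\in\{\p_s,\delta,\delta\Omega\}$ and $Y\in\{\p_y,1,\Omega\}$. Here $p$ is a polynomial in $\omega$ and $c$ is a polynomial in $y$ and $1/h$, with coefficients independent of $\delta$. If only $Q_0$ occurs, then $\Omega$ appears only through $(X,Y)=(\delta\Omega,\Omega)$.
\end{lemma}

\begin{proof}
The substitutions $t\mapsto-t$ and $(y,s)\mapsto(1-y,1-s)$ turn \eqref{in} into \eqref{out} and preserve the class of null forms. So we consider \eqref{in}, where $r=h/y$, $\Lb=y^2\p_y$ and $L=\delta^{-1}\p_s$. The identity $r\Box\varphi=-L\Lb\Phi+r^{-2}\Delta_\omega\Phi$ gives \eqref{box}. Hence
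\[
P\Phi=-\frac{\delta}{yh}\,Q(r\nabla\varphi,r\nabla\varphi).
\]
Moreover,
\[
r\,d\varphi=\delta^{-1}\Big(\p_s\Phi-\frac{\delta y}{h}\Phi\Big)d\ub
+y\Big(y\p_y\Phi+\frac1h\Phi\Big)du
+\frac yh\sum_{i,j}\omega_j\,\Omega_{ji}\Phi\,dx_i .
\]
The Cartesian components of $du$ and $d\ub$ are polynomials in $\omega$. A null form vanishes on $(du,du)$ and on $(d\ub,d\ub)$. Each remaining product contains a factor $y$ and at most one factor $\delta^{-1}$, which gives \eqref{terms}. Finally, $Q_0$ does not couple the angular part to $du$ or $d\ub$.
\end{proof}

\subsection{Weights and Products}
The definition of $A_m$ enters the existence proof through the inequality
\begin{equation}\label{key}
A_m(\delta)\,k\leq m(k)^2+\delta^{1/2}k\,m(k),\qquad k\geq1 .
\end{equation}
Indeed, $m(k)^2/k\geq A_m(\delta)$ for $k\leq k_\delta$, and $\delta^{1/2}m(k)\geq A_m(\delta)$ for $k\geq k_\delta$.

The fields $\Omega$ commute with $\Pi_\ell$, and $\|\Omega f\|_{N,\rho}\leq\|\Lambda f\|_{N,\rho}$.

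\begin{lemma}\label{product}
For $N\geq3$ and $\rho\geq0$,
\[
\|fg\|_{N,\rho}\leq C_N\big(\|f\|_{3,\rho}\|g\|_{N,\rho}+\|f\|_{N,\rho}\|g\|_{3,\rho}\big).
\]
\end{lemma}

\begin{proof}
Since $m(k)/k$ is nonincreasing, $m$ is subadditive. Put $f_j=\Pi_jf$ and $F_j=e^{\rho m(j+1)}\|f_j\|_{L^2}$, and define $g_k$, $G_k$ likewise. By symmetry it is enough to treat $\sum_{j\leq k}f_jg_k$. We have $\Pi_\ell(f_jg_k)=0$ unless $|\ell-k|\leq j$. In that case $\ell+1\leq2(k+1)$ and $m(\ell+1)\leq m(j+1)+m(k+1)$. The addition theorem gives $\|f_j\|_{L^\infty}\lesssim(j+1)^{1/2}\|f_j\|_{L^2}$. Therefore
\[
\Big\|\Pi_\ell\sum_{j\leq k}f_jg_k\Big\|_{N,\rho}
\lesssim\sum_j(j+1)^{1/2}F_j\sum_{|k-\ell|\leq j}(k+1)^NG_k .
\]
By Minkowski's inequality, the right hand side has square sum in $\ell$ at most a constant times $\big(\sum_j(j+1)^{3/2}F_j\big)^2\|g\|_{N,\rho}^2$. By Cauchy--Schwarz, $\sum_j(j+1)^{3/2}F_j\lesssim\|f\|_{3,\rho}$.
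\end{proof}

In particular, multiplication by a polynomial in $\omega$ is bounded for $\|\cdot\|_{N,\rho}$, uniformly in $0\leq\rho\leq2$.

\subsection{Extension of Smooth Functions}
We use two classical facts. The first is Stein's theorem \cite[Chapter VI]{S}: a bounded Lipschitz domain has one linear extension operator that is bounded on $W^{k,\infty}$ for every $k$.

The second is Borel's lemma, in the following form. Let $c_0,c_1,\dots$ be smooth functions on a compact manifold, possibly with boundary. Suppose $\sum_{j\leq K}\|c_j\|_{C^K}\leq\eta$ with $\eta>0$. Let $\chi_0\in C_c^\infty(-\frac18,\frac18)$ equal $1$ near $0$. Take $\lambda_j=1$ for $j\leq K$, and let $\lambda_j$ grow fast enough for $j>K$. Then
\begin{equation}\label{borel}
B=\sum_j\chi_0(\lambda_j\tau)\frac{\tau^j}{j!}c_j
\end{equation}
converges in $C^\infty$, satisfies $\p_\tau^jB|_{\tau=0}=c_j$ for all $j$, and has $\|B\|_{C^K}\lesssim\eta$.

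\section{Initial Data for the Pulse Region}\label{data}

All our problems are cases of one model problem on
\[
\cR=\{0\leq s\leq1,\ \gamma(s)\leq y\leq1\},\qquad \Gamma=\{y=\gamma(s)\}.
\]
We always require $\Phi=0$ on $s=0$. There are two kinds of data on $\Gamma$.
\begin{itemize}
\item \emph{Characteristic data.} Here $\gamma\equiv0$. We prescribe $\Phi|_\Gamma=d_0(s,\omega)$, and we set $d_1=0$ by convention.
\item \emph{Cauchy data.} Here $\gamma(s)=1-(1+\delta(1-s))^{-1}$, so that $\Gamma$ is $\{t=1\}$ in the coordinates \eqref{out} and $-\delta\leq\gamma'<0$. We prescribe $\Phi|_\Gamma=d_0$ and $\p_y\Phi|_\Gamma=d_1$.
\end{itemize}
The functions $d_0,d_1$ are smooth and vanish near $s=0$. In both cases $\p_s\Phi|_\Gamma=\p_sd_0-\gamma'd_1$. Each line $s=\text{const}$ in $\cR$ starts on $\Gamma$. Each line $y=\text{const}$ starts either on $s=0$, where $\p_y\Phi=0$, or, for Cauchy data, on $\Gamma$. We measure the data by
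\[
I_N=\sup_s\big(\|\p_sd_0\|_{N,1}+\|d_1\|_{N,1}\big).
\]

In the model problem, $a$ is any smooth function satisfying \eqref{a}. For $0<b\leq1$, we say that $\cN$ is \emph{of type $b$} if it is a finite sum of terms \eqref{terms} with $c$ smooth and
\[
X\in\{\p_s,1,b\Omega\},\qquad Y\in\{\p_y,1,b\Omega\}.
\]
Constants will depend on $\cN$ only through the number of terms, the polynomials $p$ and $\sup|c|$. We put
\[
\cD\Phi=(\p_y\Phi,\ \p_s\Phi,\ \Phi,\ b\Lambda\Phi),\qquad
\theta=\min\{1,A_m(\delta)/b\}.
\]
The nonlinearity in \eqref{reduced} is of type $1$, and then $\theta\geq A_m(\delta)/m(1)^2$. If only $Q_0$ occurs, it is of type $\delta^{1/2}$, and then $\theta=1$. Using this value of $b$ below proves Remark \ref{Q0}.

\section{A priori Estimates in the Pulse Region}

Throughout this section,
\[
\rho(y,s)=1-\tfrac14(y+s)\in[\tfrac12,1].
\]

\subsection{Energy Estimates for One Harmonic}

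\begin{lemma}\label{mode}
Let $\phi$ take values in the harmonics of degree $\ell$, with $\phi$, $\phi_y$, $\phi_s$, $\phi_{ys}$ continuous on $\cR$. Suppose that $P\phi=F$, that $\phi=0$ on $s=0$, and that $\phi$ has data $d_0,d_1$. Write $|\cdot|$ for the $L^2(\Sp)$ norm, $k=\ell+1$, and $d^2=\int_0^1(|\p_sd_0|^2+|d_1|^2)\,ds$. Then for every $\mu\geq1$, with $w=e^{2\mu\rho}$,
\begin{multline}\label{modeest}
\mu\sup_s\int_{\gamma(s)}^1w|\phi_y|^2dy
+\iint_\cR w\Big(\mu^2|\phi_y|^2+\mu^2|\phi_s|^2+(\mu^4+\delta k^2\mu^2)|\phi|^2\Big)\\
\leq C\iint_\cR w|F|^2+C\mu^3k^2e^{2\mu}d^2,
\end{multline}
where $C$ is an absolute constant.
\end{lemma}

\begin{proof}
Let $\lambda=\ell(\ell+1)$, $E_1=w(|\phi_s|^2+\delta\lambda a|\phi|^2)$ and $E_2=w(|\phi_y|^2+\delta\lambda a|\phi|^2)$. We have $w_y=w_s=-\mu w/2$, and \eqref{a} gives $-(\p_y+\p_s)(aw)\geq\mu aw/2$. Multiplying $\phi_{ys}+\delta\lambda a\phi=F$ by $2w(\phi_y+\phi_s)$, we get
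\begin{align*}
\p_yE_1+\p_sE_2+\frac\mu2w\big(|\phi_y|^2+|\phi_s|^2+\delta\lambda a|\phi|^2\big)
&\leq2w|F|\,|\phi_y+\phi_s|\\
&\leq\frac\mu4w\big(|\phi_y|^2+|\phi_s|^2\big)+\frac8\mu w|F|^2 .
\end{align*}
Integrate over $\cR\cap\{s\leq s_1\}$. The fluxes through $y=1$ and $s=s_1$ are nonnegative, and the flux through $s=0$ vanishes. The flux entering through $\Gamma$ is
\[
\int_0^{s_1}\big(E_1+|\gamma'|E_2\big)\big|_\Gamma\,ds\leq Ck^2e^{2\mu}d^2,
\]
where we used $d_0(0)=0$. After multiplication by $\mu$, this bounds the terms of \eqref{modeest} that contain $\phi_y$ or $\phi_s$. It also bounds $\delta\lambda\mu^2\iint w|\phi|^2$.

Next, integrate the identity $\p_s(w|\phi|^2)+\frac\mu2w|\phi|^2=2w\,\phi\cdot\phi_s$ over $\cR$. This gives the Hardy inequality
\[
\frac\mu4\iint w|\phi|^2\leq\frac4\mu\iint w|\phi_s|^2+e^{2\mu}d^2 .
\]
Multiplying by $\mu^3$, we bound $\mu^4\iint w|\phi|^2$. Since $\delta k^2\leq2\delta\lambda+1$, \eqref{modeest} follows.
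\end{proof}

Call $\Phi$ \emph{regular} if $\Phi$, $\p_y\Phi$, $\p_s\Phi$ and $\p_y\p_s\Phi$ belong to $C(\cR;C^\infty(\Sp))$. Let $F\in C(\cR;C^\infty(\Sp))$ vanish near $s=0$. For each harmonic, the problem $P\Phi=F$ with data $d_0,d_1$ is a linear Volterra equation, so it has a unique solution. By \eqref{modeest} with $\mu=1$ and the equation, these solutions and their derivatives $\p_y$, $\p_s$, $\p_y\p_s$ decay uniformly faster than any power of $\ell$. Their sum is therefore the unique regular solution. It vanishes for $s\leq s_0$ if $F$, $d_0$ and $d_1$ do.

\subsection{The Main Estimates}
For functions on $\cR\times\Sp$ define
\[
\|F\|_{L^2_N}^2=\iint_\cR\|F(y,s)\|^2_{N,\rho(y,s)}\,dy\,ds,\qquad
\|F\|_{L^\infty_N}=\sup_\cR\|F(y,s)\|_{N,\rho(y,s)},
\]
and
\begin{align*}
\|\Phi\|_{\cX_N}&=\theta\|\cD\Phi\|_{L^2_{N+2}}+\|\Phi\|_{L^\infty_{N+2}}+\|\cD\Phi\|_{L^\infty_N},\\
\|F\|_{\mathcal Y_N}&=\|F\|_{L^2_{N+2}}+\|F\|_{L^\infty_N}.
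\end{align*}

\begin{MAE}
Let $N\geq3$ and let $\cN$ be of type $b$. For regular $\Phi,\Psi$, with $\Phi$ having data as in Section \ref{data},
\begin{align}
\|\Phi\|_{\cX_N}&\lesssim\|P\Phi\|_{\mathcal Y_N}+I_{N+4},\label{linear}\\
\|\cN(\Phi,\Psi)\|_{\mathcal Y_N}&\lesssim\theta^{-1}\|\Phi\|_{\cX_N}\|\Psi\|_{\cX_N}.\label{bilinear}
\end{align}
\end{MAE}

\begin{proof}
Let $M$ be the right hand side of \eqref{linear}. Apply Lemma \ref{mode} to $\Pi_\ell\Phi$ with $\mu=m(k)$, multiply by $k^{2N+4}$ and sum in $\ell$. We have $\mu^3k^2\lesssim k^4$, and \eqref{key} gives $\theta bk\leq\mu^2+\delta^{1/2}k\mu$. Hence
\[
\theta^2\|\cD\Phi\|^2_{L^2_{N+2}}+\sup_s\int_{\gamma(s)}^1\|\p_y\Phi\|^2_{N+2,\rho(y,s)}\,dy\lesssim M^2 .
\]
Since $\rho$ decreases in $y$ and in $s$, the norm used at a point is dominated by the norm used at any earlier point of a coordinate line. Integrating $\p_y\Phi$ from $\Gamma$ therefore gives $\|\Phi\|_{L^\infty_{N+2}}\lesssim M$. The identity $\p_y\p_s\Phi=\delta a\Delta_\omega\Phi+P\Phi$ then gives $\|\p_y\p_s\Phi\|_{L^\infty_N}\lesssim M$. Integrating this in $y$ and in $s$ bounds $\p_s\Phi$ and $\p_y\Phi$ in $L^\infty_N$. This proves \eqref{linear}.

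By Lemma \ref{product}, for $N'\geq3$ and $0\leq\rho'\leq1$,
\begin{equation}\label{tame}
\|\cN(\Phi,\Psi)\|_{N',\rho'}\lesssim
\|\cD\Phi\|_{3,\rho'}\|\cD\Psi\|_{N',\rho'}+\|\cD\Phi\|_{N',\rho'}\|\cD\Psi\|_{3,\rho'} .
\end{equation}
Take $\rho'=\rho(y,s)$. With $N'=N$, put both factors in $L^\infty$. With $N'=N+2$, put the factor of order $3$ in $L^\infty$ and the other in $L^2$. This proves \eqref{bilinear}.
\end{proof}

\subsection{Higher Order Estimates on the Last Cone}
The next lemma is for equation \eqref{reduced} itself, in the outgoing coordinates. The last cone is $\{s=1\}=\{u=0\}$, and $\p_u=\delta^{-1}\p_s$. As in \cite{WY,MPY}, transversal derivatives are small on this cone although they are large inside the pulse.

\begin{lemma}\label{cone}
Let $K\geq1$, $N\geq4K+1$, $0<\eta\leq1$ and $0<y_1\leq1$. Let $\Phi$ be a smooth solution of \eqref{reduced} on $\cR\cap\{y\leq y_1\}$ that vanishes on $s=0$. Assume:
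\begin{enumerate}
\item $\|\Phi\|_{H^N}+\|\p_y\Phi\|_{H^N}+\|\p_s\Phi\|_{H^N}\leq\eta$ everywhere;
\item in the case of Cauchy data, $\|\p_y^k\Phi\|_{H^N}\leq\eta$ on $\Gamma$ for $k\leq K$;
\item $\|\p_u^j\Phi\|_{H^N}\leq\eta$ at $(y,s)=(0,1)$ for $j\leq K$.
\end{enumerate}
Then $\|\p_y^k\Phi\|_{H^{N+2-2K}}\lesssim\eta$ everywhere for $k\leq K$, and
\[
\|\p_y^k\p_u^j\Phi\|_{H^{N+2-4K}}\lesssim\eta\quad\text{on }s=1,\qquad j,k\leq K .
\]
\end{lemma}

\begin{proof}
We first show by induction that
\[
\|\p_y^k\Phi\|_{H^{N+2-2k}}+\|\p_y^{k-1}\p_s\Phi\|_{H^{N+2-2k}}\lesssim\eta,\qquad 1\leq k\leq K .
\]
The case $k=1$ is (1). Assume the bound up to some $k<K$. The coefficients of \eqref{reduced} have $y$ derivatives bounded uniformly in $\delta$. Applying $\p_y^{k-1}$ to \eqref{reduced} expresses $\p_y^k\p_s\Phi$ through known quantities, so it is $O(\eta)$ in $H^{N-2k}$. Now apply $\p_y^k$. The only terms not yet controlled are of the form $X\Phi\cdot\p_y^{k+1}\Phi$, so
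\[
\|\p_s\p_y^{k+1}\Phi\|_{H^{N-2k}}\lesssim\eta\|\p_y^{k+1}\Phi\|_{H^{N-2k}}+\eta .
\]
Gronwall's inequality in $s$, started from $s=0$ or from (2), completes the induction.

Next divide \eqref{reduced} by $\delta$ and use $(y,u)$ as coordinates. Since $h=1-u(1-y)$, Lemma \ref{reduction} shows that the resulting equation does not contain $\delta$. Put $g_j=\p_u^j\Phi|_{u=0}$ and apply $\p_u^{j-1}$. We obtain
\[
\p_yg_j=\mathsf A\,g_j+\mathsf B_j,\qquad j\geq1 .
\]
The matrix $\mathsf A$ is linear in $g_0$, $\Omega g_0$, $\p_yg_0$. The term $\mathsf B_j$ is a polynomial without constant term in $g_i$, $\Omega g_i$, $\Delta_\omega g_i$, $\p_yg_i$ for $i<j$. All coefficients are smooth and independent of $\delta$.

Suppose $g_i=O(\eta)$ in $C^K_yH^{N+2-2K-2i}$ for $i<j$; we have proved this for $i=0$. Then $\mathsf A$ and $\mathsf B_j$ are $O(\eta)$ in $C_y^{K-1}H^{N+2-2K-2j}$. By (3), Gronwall's inequality and the equation, $g_j=O(\eta)$ in $C_y^KH^{N+2-2K-2j}$.
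\end{proof}

\section{Existence of Solutions}

\subsection{Existence in the Pulse Region}

\begin{proposition}\label{exist}
Let $N\geq3$ and let $\cN$ be of type $b$. There is $\eps_N>0$, independent of $\delta$, $a$ and $b$, with the following property. If $I_{N+4}\leq\eps_N\theta$, then $P\Phi=\cN(\Phi,\Phi)$ has a solution $\Phi\in C^\infty(\cR\times\Sp)$ with the given data, and $\|\Phi\|_{\cX_N}\lesssim I_{N+4}$. It vanishes near $s=0$, and it is the only $C^2$ solution.
\end{proposition}

\begin{proof}
\emph{Convergence.} Let $\Phi_0=0$, and let $\Phi_{j+1}$ be the regular solution of $P\Phi_{j+1}=\cN(\Phi_j,\Phi_j)$ with the given data. All $\Phi_j$ vanish in a fixed neighborhood of $s=0$. By \eqref{linear} and \eqref{bilinear},
\begin{align*}
\|\Phi_{j+1}\|_{\cX_N}&\leq CI_{N+4}+C\theta^{-1}\|\Phi_j\|^2_{\cX_N},\\
\|\Phi_{j+1}-\Phi_j\|_{\cX_N}&\leq C\theta^{-1}\big(\|\Phi_j\|_{\cX_N}+\|\Phi_{j-1}\|_{\cX_N}\big)\|\Phi_j-\Phi_{j-1}\|_{\cX_N}.
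\end{align*}
If $8C^2\eps_N\leq1$, the sequence stays in the ball of radius $2CI_{N+4}$ and converges to a solution $\Phi$.

\emph{Angular regularity.} In the rest of the proof, constants may depend on $\delta$, $b$ and the data, but not on $j$. Fix $M\geq3$. Use Lemma \ref{mode} with the same number $\mu$ for all harmonics, and use \eqref{tame} with $\rho'=0$. Since $\cD\Phi_j$ is bounded in $L^\infty(\cR;H^3)$, we get
\begin{equation}\label{large}
\mu\|e^{\mu\rho}\cD\Phi_{j+1}\|_{L^2(\cR;H^M)}
\leq C_M\|e^{\mu\rho}\cD\Phi_j\|_{L^2(\cR;H^M)}+C_{M,\mu},
\end{equation}
with $C_M$ independent of $\mu$. Taking $\mu\geq2C_M$, we see that $\cD\Phi_j$ is bounded in $L^2(\cR;H^M)$. The first term of \eqref{modeest} then bounds $\Phi_j$ in $L^\infty(\cR;H^M)$. This holds for every $M$.

Let $q_j=\|\p_y\Phi_j\|_{H^M}+\|\p_s\Phi_j\|_{H^M}$, extended by zero outside $\cR$. Integrating the equation along the coordinate lines and using \eqref{tame} gives
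\[
q_{j+1}(y,s)\leq C+C\int_0^yq_j(y',s)\,dy'+C\int_0^sq_j(y,s')\,ds' .
\]
By induction, $q_j\leq2Ce^{4C(y+s)}$. Interpolation now shows that $\Phi_j\to\Phi$ in $C^1(\cR;H^M)$ for every $M$.

\emph{Regularity in $y$ and $s$.} Suppose $\Phi\in C^i(\cR;C^\infty(\Sp))$ with $i\geq1$. By the equation, $\p_y\p_s\Phi$ is of class $C^{i-1}$. Hence all mixed derivatives of order $i+1$ are continuous. For fixed $(s,\omega)$, the equation is a linear ordinary differential equation in $y$ for $\p_s\Phi$, with smooth initial values. Its coefficients involve only $\Phi$, angular derivatives of $\Phi$, and $\p_y\Phi$, so they have $i$ continuous derivatives in $s$. Differentiable dependence on parameters shows that $\p_s^{i+1}\Phi$ exists and is continuous, with all its angular derivatives. The same argument with $y$ and $s$ exchanged applies to $\p_y^{i+1}\Phi$. The corner at $s=0$ plays no role, since $\Phi$ vanishes near it. Thus $\Phi$ is smooth.

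\emph{Uniqueness.} The difference $\Theta$ of two $C^2$ solutions has zero data and satisfies $\|P\Theta\|_{L^2(\Sp)}\leq C\|\cD\Theta\|_{L^2(\Sp)}$. As in \eqref{large}, we get $\mu\|e^{\mu\rho}\cD\Theta\|_{L^2}\leq C\|e^{\mu\rho}\cD\Theta\|_{L^2}$ for all $\mu\geq1$. So $\Theta=0$.
\end{proof}

\subsection{Existence from Past Null Infinity}
To prove Main Theorem 2, use the coordinates \eqref{in} and the characteristic data $d_0=A\psi$. Then $I_7=A[\psi]_{7,1}$. Proposition \ref{exist} with $N=3$ and $b=1$ gives a unique solution $\Phi$, smooth up to $y=0$. The function $\varphi=\Phi/r$, extended by zero to $\ub\leq0$, has all the required properties. \qed

\subsection{Existence in the Interior Region}
We prove Main Theorem 1(a). The solution is zero for $u\leq-\delta$. In $\{-\delta\leq u\leq0,\ t\geq1\}$ we use the coordinates \eqref{out} and the Cauchy data $d_0=f_0$, $d_1=\ub^2f_1$. Then $I_{24}\lesssim\mathcal P$. Proposition \ref{exist} with $N=20$ gives a solution $\Phi$, smooth up to $y=1$, with $\|\Phi\|_{\cX_{20}}\lesssim\eps$.

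The bounds on $\mathcal P$ and $\mathcal S$ give hypotheses (2) and (3) of Lemma \ref{cone}, with $N=20$, $K=4$ and $\eta=C\eps$. For (3), note that the jet of $\varphi$ on the sphere $t=r=1$ is determined by the jets of the data at $r=1$. Since $H^6(\Sp)\subset C^4(\Sp)$, we obtain
\begin{equation}\label{jets}
\big\|\p_u^j\Phi|_{u=0}\big\|_{C^4([0,1]\times\Sp)}\lesssim\eps,\qquad j\leq4 .
\end{equation}
It remains to solve in $\cK=\{t\geq1,\ r\leq t\}$.

\emph{Step 1: inversion.} Put
\[
\vartheta=\frac1{(t+1)^2-r^2},\qquad \xi=(\xi^0,\xi')=\vartheta\cdot(t+1,x),\qquad \varphi=\vartheta\widetilde\varphi .
\]
Then $\vartheta=(\xi^0)^2-|\xi'|^2$ and $\Box\varphi=\vartheta^3\Box_\xi\widetilde\varphi$. Moreover,
\[
\p_\alpha\varphi=\vartheta\Big(\vartheta\,\p_{\xi^\alpha}\widetilde\varphi+2\xi_\alpha\big(\xi^\beta\p_{\xi^\beta}\widetilde\varphi+\widetilde\varphi\big)\Big).
\]
A null form evaluated on $(\xi,\xi)$ is a multiple of $\vartheta$. So \eqref{main} becomes
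\begin{equation}\label{conformal}
\Box_\xi\widetilde\varphi=\widetilde Q[\widetilde\varphi],
\end{equation}
where $\widetilde Q$ is a quadratic form in $(\widetilde\varphi,\p_\xi\widetilde\varphi)$ with coefficients polynomial in $\xi$.

We have
\[
\xi^0+|\xi'|=\frac1{1+2u},\qquad \xi^0-|\xi'|=\frac{1-y}{3-y},\qquad \widetilde\varphi=\frac{\Phi}{|\xi'|}.
\]
Thus $(y,u,\omega)$ are smooth coordinates in $\xi$ space for $0\leq y\leq1$ and $|u|\leq\frac18$. Let $\widetilde\cK$ be the closure of the image of $\cK$. It lies in the compact cone $\mathcal C=\{|\xi'|\leq\xi^0\leq1\}$. Its boundary relative to $\mathcal C$ has two parts: the image $\Sigma$ of the disc $\{t=1,\ r\leq1\}$, and the cone $\Sigma'=\{u=0,\ 0\leq y\leq1\}$.

\emph{Step 2: an approximate solution.} Extend the data from $\{r\leq1\}$ to smooth compactly supported data of size $O(\eps)$ in $C^{24}$. Solve \eqref{main} with these data near $t=1$, cut off outside a small neighborhood of the disc, and transform to the variables $\xi$. This gives $v_0\in C^\infty(\mathcal C)$ with $\|v_0\|_{C^8}\lesssim\eps$. It solves \eqref{conformal} near $\Sigma$ and has the right data on $\Sigma$.

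Let $c_j=\p_u^j(\Phi/|\xi'|-v_0)|_{u=0}$. The jets of both functions on the sphere $t=r=1$ are determined by the same data, so every $c_j$ vanishes to infinite order at $y=0$. By \eqref{jets}, $\|c_j\|_{C^4}\lesssim\eps$ for $j\leq4$. Define $B$ by \eqref{borel} with $\tau=u$ and $K=4$, and extend it by zero to the rest of $\mathcal C$.

Then $v=v_0+B$ is smooth on $\mathcal C$ and $\|v\|_{C^4}\lesssim\eps$. It has the same jet as $v_0$ on $\Sigma$, and the same jet as the pulse solution on $\Sigma'$. Hence $\Box_\xi v-\widetilde Q[v]$ vanishes to infinite order on $\Sigma\cup\Sigma'$. Let $E$ equal this function on $\widetilde\cK$ and zero elsewhere in $\mathcal C$. Then $E\in C^\infty(\mathcal C)$ and $\|E\|_{C^2}\lesssim\eps$.

\emph{Step 3: the correction.} Extend $v$ and $E$ to $C_c^\infty(\R^4)$, with comparable norms and support in a fixed ball. Solve
\[
\Box_\xi z=\widetilde Q[v+z]-\widetilde Q[v]-E,\qquad 0\leq\xi^0\leq1,
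\]
with zero Cauchy data on $\xi^0=1$. The solution is supported in a fixed ball, where the coefficients are bounded. Let $e(\xi^0)$ be the norm of $(z,\p_{\xi^0}z)$ in $H^3\times H^2$. The energy inequality gives
\[
e(\xi^0)\lesssim\int_{\xi^0}^1\big(\eps+\eps e+e^2\big).
\]
For small $\eps$, the solution therefore exists and is smooth on the whole interval, with $e\lesssim\eps$.

The set $\cK$ contains its causal future. By finite speed of propagation, $z=0$ in $\mathcal C\setminus\widetilde\cK$, so $z$ vanishes to infinite order on $\Sigma\cup\Sigma'$. Thus $\varphi=\vartheta(v+z)$ solves \eqref{main} in $\cK$, takes the given data, and joins the pulse solution smoothly. Finally, $\vartheta\leq1/(2t)$ in $\cK$ and $r\geq t$ in the pulse region, so $|\varphi|\lesssim\eps/t$. \qed

\subsection{Cauchy Data with a Given Profile}
We construct data by solving for a short time from the cone $\ub=1$. The smallness required in the next lemma does not involve $A_m(\delta)$.

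\begin{lemma}\label{prepare}
Let $g$ be a profile with $[g]_{130,2}\leq\eta$, where $\eta>0$ is sufficiently small, independently of $\delta$. In the outgoing coordinates, \eqref{reduced} has a smooth solution on $\{0\leq y\leq\delta,\ 0\leq s\leq1\}$ that vanishes near $s=0$ and equals $g$ on $y=0$. Its Cauchy data on $\{t=1,\ 1\leq r\leq1+2\delta\}$ extend to smooth data, compactly supported in $\{r<1+2\delta\}$, with
\[
\mathcal P+\mathcal S\lesssim\eta,\qquad \|f_0-g\|_{C^1}\lesssim\delta\eta .
\]
\end{lemma}

\begin{proof}
Put $y=\delta\tilde y$. The equation becomes $\p_{\tilde y}\p_s\Phi-\delta^2a\Delta_\omega\Phi=\delta\cN(\Phi,\Phi)$ on the unit square. In these variables $\delta\cN$ is of type $b=\delta$. Apply Proposition \ref{exist} with $N=126$, with $\delta^2$ in place of $\delta$, and with the weight $2m$. Since $A_{2m}(\delta^2)\geq\delta$, we have $\theta=1$. Since $\rho\geq\frac12$, the solution satisfies, in the norms associated with $m$,
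\[
\|\Phi\|_{128,1}+\|\p_s\Phi\|_{126,1}\lesssim\eta .
\]
Now \eqref{reduced} and Lemma \ref{product} give $\|\p_s\p_y\Phi\|_{126,1}\lesssim\eta\|\p_y\Phi\|_{126,1}+\eta$. By Gronwall's inequality in $s$,
\[
\|\p_y\Phi\|_{126,1}+\|\p_y\p_s\Phi\|_{126,1}\lesssim\eta .
\]
The surface $t=1$ is the graph $y=\gamma(s)$, with $0\leq\gamma\leq\delta$ and $|\gamma'|\leq\delta$. Also $L=(1-y)^2\p_y$. The bounds for $\mathcal P$ and $f_0-g$ follow.

Apply Lemma \ref{cone} with characteristic data, $y_1=\delta$, $N=126$ and $K=25$. Hypothesis (3) holds because $g$ vanishes near $s=1$. The first conclusion bounds $f_2,f_3,f_4$ in $H^{20}$ by $C\eta$. The second shows that $\p_r^j\varphi^{(0)}$ and $\p_r^j\varphi^{(1)}$ are $O(\eta)$ in $C^{24}(\Sp)$ at $r=1$, for $j\leq24$. Extend the data to $r\leq1$ by \eqref{borel} with $\tau=r-1$ and $K=24$. Then $\mathcal S\lesssim\eta$.
\end{proof}

Taking $g=A\psi$ gives \eqref{realize}. This completes the proof of Main Theorem 1.

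\section{Breakdown above the Critical Amplitude}

\subsection{The Profile}
Let $m$ be a weight with $m(k)/\log k\to\infty$. Choose $\zeta\in C_c^\infty(0,1)$ with $0\leq\zeta\leq1$ and $\zeta=1$ on $[\frac14,\frac34]$. Choose a smooth nondecreasing $\chi$ with $\chi=0$ on $(-\infty,0]$ and $\chi=1$ on $[1,\infty)$. Let $Y_\ell$ be the harmonic $(\omega_1+i\omega_2)^\ell$, normalized in $L^2$, so that $\Omega_{12}Y_\ell=i\ell Y_\ell$. Define
\begin{equation}\label{profile}
\psi^1=2s\,\zeta(s),\qquad
\psi^2=\zeta(s)\Big(-1+\sum_{\ell\geq1}e^{-3m(\ell+1)}\chi\big(\ell(s-\tfrac14)\big)\operatorname{Re}Y_\ell\Big).
\end{equation}
Since $e^{-m(k)}$ decays faster than any power of $k$, $\psi$ is smooth and belongs to $\mathcal G_m$.

\subsection{Growth of One Harmonic}

\begin{proposition}\label{blow}
Let $\delta$ be sufficiently small and $A\geq1200\,A_m(\delta)$. In either of the coordinate systems \eqref{in}, \eqref{out}, the system \eqref{example} has no $C^2$ solution on $\{0<y\leq\frac12,\ 0\leq s\leq1\}$ that vanishes on $s=0$ and satisfies
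\[
r\varphi^1\to A\psi^1,\qquad r(e^{\varphi^2}-1)\to A\psi^2\qquad\text{uniformly as }y\to0 .
\]
\end{proposition}

\begin{proof}
Suppose that such a solution exists.

\emph{Step 1: a linear equation.} Integrate the equation $P(r\varphi^1)=0$ over $[y_0,y]\times[0,s]$, one harmonic at a time, and let $y_0\to0$. Each harmonic solves a Volterra equation, which has only one bounded solution. Hence $\varphi^1=A\psi^1(s)/r$.

The function $W=e^{\varphi^2}$ satisfies
\[
\Box W=Q_{12}(\nabla\varphi^1,\nabla W)=r^{-1}\p_r\varphi^1\,\Omega_{12}W .
\]
Put $Z=r(W-1)$. We have $\p_rs=\pm1/(2\delta)$, with the upper sign for \eqref{in}. By \eqref{box},
\[
PZ=-Aa\Big(\pm\tfrac12\p_s\psi^1-\frac{\delta\psi^1}{r}\Big)\Omega_{12}Z .
\]
The spherical mean of $Z$ is annihilated by $\p_y\p_s$, so it equals $-A\zeta(s)$. Since $W>0$, we have $Z>-r$. At $y=s=\frac12$ we have $r<3$, and therefore $A<3$. Since $Z$ has nonpositive mean and $r\leq2/y$, we also get
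\begin{equation}\label{L1}
\int_{\Sp}|Z|\leq8\pi r\leq\frac{16\pi}{y}.
\end{equation}

\emph{Step 2: the critical harmonic.} Let $\ell=\lfloor k_\delta\rfloor-1$ and $\mu=m(k_\delta)$. Both tend to infinity as $\delta\to0$, and we may assume $\ell\geq\max\{2,k_\delta/2\}$. The function $z=\int_{\Sp}Z\,\overline{Y_\ell}$ satisfies
\[
z_{ys}=Vz,\qquad
V=-a\Big(\delta\ell(\ell+1)+i\ell A\Big(\pm\tfrac12\p_s\psi^1-\frac{\delta\psi^1}{r}\Big)\Big).
\]
The potential $V$ is smooth up to $y=0$. As in Step 1,
\begin{equation}\label{volterra}
z(y,s)=z(0,s)+\int_0^y\!\!\int_0^sVz .
\end{equation}
For $s\leq\frac34$ we have $z(0,s)=\frac A2e^{-3m(\ell+1)}\chi(\ell(s-\frac14))$. It follows that $z$ is smooth up to $y=0$ and vanishes for $s\leq\frac14$.

We work on the square $S=[0,\frac12]\times[\frac14,\frac34]$, and set
\[
\nu=-\delta\ell(\ell+1)\mp i\ell A,\qquad \beta=\sqrt\nu,\qquad \kappa=\operatorname{Re}\beta>0 .
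\]
By \eqref{Am}, $\delta(\ell+1)\leq A_m(\delta)\leq A$. Hence $A\ell\leq|\nu|\leq6\ell$ and $|\arg\nu|\leq3\pi/4$. Since $\cos(3\pi/8)>\frac13$,
\begin{equation}\label{kappa}
\kappa^2\geq\frac{|\nu|}9\geq\frac{1200\,A_m(\delta)\,k_\delta}{18}\geq64\mu^2 .
\end{equation}
On $S$ we have $\p_s\psi^1=2$ and $a=1+O(\delta)$. Also $\delta\ell\leq A<3$. Therefore
\begin{equation}\label{Vnu}
|V-\nu|\leq C\delta|\nu|\leq C_0\quad\text{on }S,
\end{equation}
with $C_0$ an absolute constant.

For $y\leq1/|\nu|$, \eqref{volterra} and Gronwall's inequality give $|z|\lesssim1$. For $y\geq1/|\nu|$, we use \eqref{L1} and $\|Y_\ell\|_{L^\infty}\lesssim\ell^{1/2}$. Altogether,
\begin{equation}\label{upper}
\sup_S|z|\lesssim\ell^{3/2}.
\end{equation}

\emph{Step 3: a decaying solution.} Let $\p^+S$ be the union of the sides $y=\frac12$ and $s=\frac34$. Let $q$ be the smooth solution on $S$ of the linear Goursat problem
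\[
q_{ys}-\beta(q_y+q_s)=(V-\nu)(1+q),\qquad q|_{\p^+S}=0 .
\]
Then $G=e^{-\beta(y+s-1/4)}(1+q)$ satisfies $G_{ys}=VG$.

Put $J=\|q_y+q_s\|_{L^2(S)}$. Integration along diagonals from $\p^+S$ gives $\|q\|_{L^2(S)}\leq J$. Multiply the equation for $q$ by $-\overline{(q_y+q_s)}$, take the real part, and integrate over $S$. With \eqref{Vnu} we obtain
\[
\frac12\int|q_s(0,s)|^2ds+\frac12\int|q_y(y,\tfrac14)|^2dy+\kappa J^2\leq C_0(1+J)J .
\]
For small $\delta$ we have $\kappa\geq2C_0$, and the right hand side is at most $\kappa J^2+C_0^2/(2\kappa)$. Since $q(0,\frac34)=0$, it follows that
\[
\sup_s|q(0,s)|\leq C_0\kappa^{-1/2}.
\]
Also $|\beta|/\ell\leq(6/\ell)^{1/2}$. Both bounds tend to zero with $\delta$. Thus for small $\delta$,
\begin{equation}\label{G}
\operatorname{Re}G(0,s)\geq\tfrac12\qquad\text{for }\ \tfrac14\leq s\leq\tfrac14+\tfrac1\ell .
\end{equation}

\emph{Step 4: duality.} We have $\p_y(z_sG)=\p_s(zG_y)$. Integrate this over $S$, use $z(y,\frac14)=0$, and integrate by parts on the side $y=\frac12$. This gives
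\[
\int(z_sG)(0,s)\,ds=(zG)(\tfrac12,\tfrac34)-\int(zG_s)(\tfrac12,s)\,ds-\int(zG_y)(y,\tfrac34)\,dy .
\]
On $\p^+S$ we have $G=e^{-\beta(y+s-1/4)}$, and only tangential derivatives of $G$ appear. By \eqref{upper}, the right hand side is $O(\ell^2e^{-\kappa/2})$.

On the left, $z_s(0,\cdot)$ is nonnegative and supported in $[\frac14,\frac14+\frac1\ell]$, and its integral is at least $\frac A2e^{-3\mu}$. By \eqref{G}, the left hand side has real part at least $\frac A4e^{-3\mu}$. Finally, $A\geq A_m(\delta)\geq1/k_\delta$, and $\kappa\geq8\mu$ by \eqref{kappa}. We conclude that
\[
e^{m(k_\delta)}\leq e^{\kappa/2-3\mu}\lesssim k_\delta^3 .
\]
For small $\delta$ this contradicts $m(k)/\log k\to\infty$.
\end{proof}

\subsection{Proof of Main Theorem 3}
Let $\psi$ be given by \eqref{profile}.

(a) If \eqref{rad} holds, then $r(e^{\varphi^2}-1)-r\varphi^2=O(1/r)$ as $u\to-\infty$. So Proposition \ref{blow} applies in the incoming coordinates, where $y\leq\frac12$ means $u\leq-2$.

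(b) Use the outgoing coordinates. On $y=0$ the radius is $r_0(s)=1+\delta(1-s)$. Let
\[
g=\Big(A\psi^1,\ r_0\log\big(1+A\psi^2/r_0\big)\Big).
\]
Expand the logarithm and use Lemma \ref{product}. For $A\leq c$ this shows that $g$ is a profile with $[g]_{130,2}\leq CA$. Lemma \ref{prepare} gives a solution for $0\leq y\leq\delta$, and Cauchy data with $\mathcal P+\mathcal S\leq CA$.

Suppose these data had a smooth solution on $[1,2]\times\R^3$. By uniqueness in domains of dependence, it would vanish for $u\leq-\delta$ and agree with the solution of Lemma \ref{prepare} where both are defined. In the pulse region, $y\leq\frac12$ implies $t\leq2$. Together the two solutions would therefore cover $\{0\leq y\leq\frac12,\ 0\leq s\leq1\}$. This contradicts Proposition \ref{blow}. \qed

\subsection{Proof of the Corollaries}

\begin{proof}[Proof of Corollary \ref{smooth}]
Given numbers $R_1\geq4$ and $R_{j+1}\geq4R_j$, put
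\[
m(k)=1+\sum_{j\geq1}\log\big(1+\sqrt{k/R_j}\big).
\]
This is a weight, because $\log(1+x)/x$ is decreasing. It satisfies $m(1)\leq2$ and $m(k)/\log k\to\infty$. Moreover,
\begin{equation}\label{mJ}
m(k)\leq3+J\log k\qquad\text{for }R_J\leq k<R_{J+1}.
\end{equation}
By \eqref{Am}, $\delta^{-1/2}\leq k_\delta\leq4/\delta$.

Given a profile $\psi$, choose $R_J$ so large that $\sup_s\|\Pi_{k-1}\p_s\psi\|_{L^2}\leq k^{-4J}$ for all integers $k\geq R_J$. By \eqref{mJ}, $\psi\in\mathcal G_m$. Also
\[
\frac{A_m(\delta)}{\delta^{1/2}|\log\delta|}=\frac{m(k_\delta)}{|\log\delta|}\to\infty .
\]
This proves the first assertion.

For the converse, choose $R_J$ so large that $A(\delta)\geq J^2\delta^{1/2}|\log\delta|$ for $\delta\leq4/R_J$. If $R_J\leq k_\delta<R_{J+1}$, then $\delta\leq4/R_J$, and \eqref{mJ} gives
\[
A_m(\delta)\leq CJ\delta^{1/2}|\log\delta|\leq CA(\delta)/J .
\]
Since $J\to\infty$ as $\delta\to0$, we have $A(\delta)\geq1200\,A_m(\delta)$ for small $\delta$.
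\end{proof}

\begin{proof}[Proof of Corollary \ref{gevrey}]
A profile of angular Gevrey class $\sigma$ belongs to $\mathcal G_m$ for $m(k)=\max\{1,c_1k^{1/\sigma}\}$, if $c_1>0$ is small. This is a weight because $\sigma\geq2$. We have $k_\delta\geq(c_1\delta^{-1/2})^{\sigma/(\sigma-1)}$, so
\[
A_m(\delta)=\delta k_\delta\geq c_1^{\sigma/(\sigma-1)}\delta^\alpha .
\]
For the second assertion take $m(k)=k^{1/\sigma}$, for which $A_m(\delta)=\delta^\alpha$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AZ} J. Anderson and S. Zbarsky, \textit{Stability and instability of traveling wave solutions to nonlinear wave equations}, arXiv:2008.05006.

\bibitem{Ch86} D. Christodoulou, \textit{Global solutions of nonlinear hyperbolic equations for small initial data}, Comm. Pure Appl. Math. 39 (1986), 267--282.

\bibitem{Ch09} D. Christodoulou, \textit{The Formation of Black Holes in General Relativity}, European Mathematical Society, 2009.

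\bibitem{DDX} B. Ding, S. Dong and G. Xu, \textit{Global smooth solutions to 2D semilinear wave equations with large data}, arXiv:2312.08018.

\bibitem{DLY} B. Ding, Y. Lu and H. Yin, \textit{On the critical exponent $p_c$ of the 3D quasilinear wave equation $-(1+(\partial_t\phi)^p)\partial_t^2\phi+\Delta\phi=0$ with short pulse initial data. I, global existence}, arXiv:2211.16153.

\bibitem{DXY1} B. Ding, Z. Xin and H. Yin, \textit{Global smooth solutions of 2D quasilinear wave equations with higher order null conditions and short pulse initial data}, arXiv:2407.20939.

\bibitem{DXY2} B. Ding, Z. Xin and H. Yin, \textit{Blowup of smooth solutions to 2D quasilinear wave equations with higher-order null conditions and short pulse initial data}, arXiv:2610.18358.

\bibitem{FT} C. Foias and R. Temam, \textit{Gevrey class regularity for the solutions of the Navier--Stokes equations}, J. Funct. Anal. 87 (1989), 359--369.

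\bibitem{J} F. John, \textit{Blow-up for quasilinear wave equations in three space dimensions}, Comm. Pure Appl. Math. 34 (1981), 29--51.

\bibitem{KK} I. Kadar and L. Kehrberger, \textit{Scattering, polyhomogeneity and asymptotics for quasilinear wave equations from past to future null infinity}, arXiv:2501.09814.

\bibitem{K80} S. Klainerman, \textit{Global existence for nonlinear wave equations}, Comm. Pure Appl. Math. 33 (1980), 43--101.

\bibitem{K86} S. Klainerman, \textit{The null condition and global existence to nonlinear wave equations}, Lectures in Appl. Math. 23, Amer. Math. Soc., 1986, 293--326.

\bibitem{KR} S. Klainerman and I. Rodnianski, \textit{On the formation of trapped surfaces}, Acta Math. 208 (2012), 211--333.

\bibitem{LS} H. Lindblad and V. Schlue, \textit{Scattering from infinity for semilinear wave equations satisfying the null condition or the weak null condition}, arXiv:1711.00822.

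\bibitem{MPY} S. Miao, L. Pei and P. Yu, \textit{On classical global solutions of nonlinear wave equations with large data}, arXiv:1407.4492.

\bibitem{R} A. D. Rendall, \textit{Reduction of the characteristic initial value problem to the Cauchy problem and its applications to the Einstein equations}, Proc. Roy. Soc. London A 427 (1990), 221--239.

\bibitem{S} E. M. Stein, \textit{Singular Integrals and Differentiability Properties of Functions}, Princeton University Press, 1970.

\bibitem{WY} J. Wang and P. Yu, \textit{A large data regime for nonlinear wave equations}, J. Eur. Math. Soc. 18 (2016), 575--622; arXiv:1210.2056.

\bibitem{Y} S. Yang, \textit{Global solutions of nonlinear wave equations with large energy}, arXiv:1312.7265.

\bibitem{ZZ} Z. Zhang and Y. Zhou, \textit{Non-time-decaying global classical solutions to nonlinear wave equations in 3D under the null condition}, arXiv:2608.29500.

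\end{thebibliography}
\end{document}
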